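# An arithmetic Nullstellensatz without denominators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_1,\dots,f_s$ be polynomials of degree at most $d$ and length at most $H$ which generate the unit ideal of $\mathbb Z[x_1,\dots,x_n]$. We show that $1=\sum g_if_i$ with integer polynomials $g_i$ whose degree and height are both of order $d^n\log H$. Both orders are optimal. We prove corresponding forms over $\mathbb Z$ of the strong Nullstellensatz and of the Briançon–Skoda theorem.

We also determine the best degree and height of a Bézout identity for each individual system, up to a factor $O(n)$, in terms of its Łojasiewicz constants at the places of $\mathbb Q$. The main tool for the worst-case bounds is an arithmetic Bézout inequality for Rees valuations, obtained by counting torsion in an associated graded ring.

**Contents**

Introduction
1. Polynomial systems and integral closure
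2. Estimates for Rees valuations
3. An effective Nullstellensatz over $\mathbb Z$
4. Intrinsic and sparse estimates

## Introduction

Over the integers, the Nullstellensatz reads as follows.

> *If $f_1,\dots,f_s\in\mathbb Z[x_1,\dots,x_n]$ have no common zero in any finite field, then there are $g_1,\dots,g_s\in\mathbb Z[x_1,\dots,x_n]$ such that*
> $$1=g_1f_1+\dots+g_sf_s.\tag{1}$$

The results known as arithmetic Nullstellensätze concern a different statement. They assume that there is no complex zero, and they estimate an identity
$$a=g_1f_1+\dots+g_sf_s\tag{2}$$
for some nonzero integer $a$. Such an identity says nothing at the primes dividing $a$, and these results do not give $a=1$ even when that value is possible. Our first aim is a sharp effective form of (1).

The *height* $h(f)$ of a polynomial is the logarithm of its largest coefficient in absolute value. Its *length* $\|f\|_1$ is the sum of the absolute values of its coefficients.

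**Theorem 1.** *Let $f_1,\dots,f_s$ generate the unit ideal of $\mathbb Z[x_1,\dots,x_n]$. Assume $d:=\max_i\deg f_i\ge2$, and let $H\ge2$ bound the lengths of the $f_i$. Then there are $g_1,\dots,g_s\in\mathbb Z[x_1,\dots,x_n]$ such that*

- $1=g_1f_1+\dots+g_sf_s$,
- $\deg g_if_i\le 4(n+2)^2\,d^n\log_2H$,
- $h(g_i)\le 4(n+3)^2\,d^n\log\big(24(n+s)\,d^nH\big)$.

The order $d^n\log H$ cannot be lowered in either estimate. For the degree, take $n\ge 2$, $k\ge1$ and
$$x_1-2^k,\quad x_2-x_1^d,\ \dots,\ x_{n-1}-x_{n-2}^d,\quad x_{n-1}^d,\quad 1-2x_n^d .$$
The integer $2$ is both nilpotent and invertible modulo these polynomials, so they generate the unit ideal. Substitute $x_j:=2^{kd^{j-1}}$ for $j<n$ in (1), and set $M:=kd^{n-1}$. The last cofactor becomes congruent to $\sum_{j<M}2^jx_n^{dj}$ modulo $2^M$. Hence $\deg g_{n+1}f_{n+1}\ge kd^n$, while $H=2^k+1$.

For the height, take $M\ge2$ and
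$$1-Mx_1,\quad x_2-x_1^d,\ \dots,\ x_n-x_{n-1}^d,\quad x_n^d .$$
These also generate the unit ideal. Evaluating (1) at $x_j:=M^{-d^{j-1}}$ gives $h(g_{n+1})\ge d^n\log M-n\log2$, whatever the degrees are.

Over a field, degree bounds of order $d^n$ were found by Brownawell [Br] and sharpened by Kollár [Ko1] and Jelonek [Je]. Philippon [Ph2] bounded the integer $a$ in (2), and Berenstein and Yger [BY] bounded the heights of the $g_i$. Krick, Pardo and Sombra [KPS] reached the right order for (2). With $h:=\max_ih(f_i)$, they obtained
$$\deg g_i\le4nd^n,\qquad h(a),\,h(g_i)\le4n(n+1)d^n\big(h+\log s+(n+7)\log(n+1)\,d\big).$$
D'Andrea, Krick and Sombra [DKS] refined these bounds and extended them to varieties.

Less is known about (1). Aschenbrenner [As] showed that degree bounds over $\mathbb Z$ must involve the height, and he proved the bound $(2d)^{2^{O(n\log(n+1))}}(h+1)$ for general ideal membership. For the unit ideal, one can start from (2) and invert each prime factor of $a$ by applying [Ko1] modulo that prime. This gives degrees of order $d^{2n}h$. Theorem 1 replaces $d^{2n}$ by $d^n$ and gives the optimal order for the height in the same identity.

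Theorem 1 is the case $g=1$ of a result on arbitrary ideals. We write $\overline I$ for the integral closure of an ideal $I$.

**Theorem 2.** *Let $I=(f_1,\dots,f_s)$ be any ideal of $\mathbb Z[x_1,\dots,x_n]$, with $d$ and $H$ as above. Then*
$$(\sqrt I\,)^N\subset I\qquad\text{for some }N\le2(n+2)^2d^n\log_2H .$$
*Moreover, if $g\in\overline I$ has degree $e\ge 0$ and length at most $H$, there are $g_1,\dots,g_s\in\mathbb Z[x_1,\dots,x_n]$ such that*

- $g^{2n+4}=g_1f_1+\dots+g_sf_s$,
- $\deg g_if_i\le2(n+2)^2\,d^n(\log_2H+e+1)$,
- $h(g_i)\le4(n+3)^2(e+1)\,d^n\log\big(24(n+s)\,d^nH\big)$.

Over a field, degree bounds of this kind are due to Ein and Lazarsfeld [EL] and to Hickel [Hi]; see also [Ko2]. The order of $N$ is again optimal, because the ideal $(x_1-2^k,\,x_2-x_1^d,\dots,x_n-x_{n-1}^d,\,x_n^d)$ meets $\mathbb Z$ in $(2^{kd^n})$.

Many systems admit much smaller identities than the worst case suggests. The intrinsic estimate in [KPS] accounts for some of them, through the degrees and heights of certain intermediate varieties. These parameters only give upper bounds. We use one which bounds the identity from both sides.

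For a place $v$ of $\mathbb Q$ and $x\in\overline{\mathbb Q}_v^{\,n}$, set $\langle x\rangle_v:=\max\{1,|x_1|_v,\dots,|x_n|_v\}$ and $|f(x)|_v:=\max_i|f_i(x)|_v$. For an integer $k\ge0$, set
$$\lambda_v(k):=\sup_x\ \log^+\frac1{\langle x\rangle_v^k\,|f(x)|_v},\qquad \lambda(k):=\sum_v\lambda_v(k)\ \in[0,\infty].$$

**Theorem 3.** *Let $f_1,\dots,f_s\in\mathbb Z[x_1,\dots,x_n]$ have maximal degree $d\ge1$ and lengths at most $H$, where $H\ge 2$. Let $k\ge0$ and $D:=(n+2)(k+d)$.*

- *Every identity (2) with $\deg g_i\le k$ satisfies*
$$\max_i\{h(a),h(g_i)\}\ \ge\ \lambda(k)-\log s-n\log(k+1).$$
- *If $\lambda(k)<\infty$, there is an identity (2) with $\deg g_if_i\le2D$ and*
$$\max_i\{h(a),h(g_i)\}\ \le\ (n+2)\big(\lambda(k)+\log(2DsH)\big).$$

A factor of order $n$ is unavoidable here, for both the degree and the height (Example 4.2).

Our proofs also adapt to sparsity. Let $\mathcal V$ be $n!$ times the volume of the convex hull of the exponents of $1,x_1,\dots,x_n,f_1,\dots,f_s$. Theorems 1 and 2 remain true with $(n+1)\mathcal V$ in place of $d^n$. When a denominator is allowed, we obtain the following.

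**Corollary 4.** *Let $f_1,\dots,f_s$ be as in Theorem 3, without common zeros in $\mathbb C^n$. Then there is an identity (2) with*

- $\deg g_if_i\le4(n+2)^2\,\mathcal V$,
- $h(a),\,h(g_i)\le3(n+3)^3\,\mathcal V\log\big(12(n+1)(n+s)\mathcal VH\big)$.

The sparse estimate of [KPS] has an extra factor $d$ in both bounds. Its height bound also has a term exponential in $n$, which comes from an estimate for sparse resultants later improved in [So].

Our results have some limits. Theorems 1 and 2 are optimal only up to factors polynomial in $n$ and logarithmic terms. They do not address general ideal membership, and we treat no number ring other than $\mathbb Z$. For dense systems with a denominator allowed, the constants in [DKS] are better than ours.

The proof separates the degree from the height. The degree is governed by the Rees valuations of the system, as in [EL], and the new difficulty is to bound those lying over a prime $p$. They create $p$-torsion in an associated graded ring, and Hadamard's inequality limits the amount of this torsion.

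For the height, we solve the equation over $\mathbb R$ by Skoda's division theorem, whose use for the Nullstellensatz goes back to [Br]. We then move the integer solution close to the real one by rounding Koszul relations. No estimate for the coefficients of the initial integer solution is needed.

Chapter 1 fixes notation. Chapter 2 proves the inequality for Rees valuations and derives the exponent and degree bounds. Chapter 3 treats heights and completes the proofs of Theorems 1 and 2. Chapter 4 proves Theorem 3 and Corollary 4.

## 1. Polynomial systems and integral closure

Throughout, $n\ge1$ and $R:=\mathbb Z[x_1,\dots,x_n]$. We fix nonzero polynomials $f_1,\dots,f_s\in R$ with $d:=\max_i\deg f_i\ge1$, and we set $I:=(f_1,\dots,f_s)$. We also fix $H\ge2$ with $\|f_i\|_1\le H$ for all $i$. At the archimedean place we drop the index $v$.

### 1.1 Size of polynomials

The length is submultiplicative, and it bounds the Euclidean norm of the vector of coefficients. The Mahler measure $\mathrm M$ is multiplicative, and it is at least $1$ on nonzero integer polynomials. A polynomial $E$ in $N$ variables satisfies [Ph1, Lemme 1.13]
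$$\mathrm M(E)\le\|E\|_1\le(N+1)^{\deg E}\,\mathrm M(E).\tag{1.1}$$

### 1.2 Degree of a polynomial system

We use the degree of affine varieties as in [He]. It satisfies the Bézout inequality and does not increase under linear maps.

**Definition 1.1.** The *degree* $\delta$ of the system $f_1,\dots,f_s$ is the degree of the $(n+1)$-dimensional variety
$$X:=\{(x,\ z,\ zf_1(x),\dots,zf_s(x))\ :\ (x,z)\in\mathbb A^{n+1}\}\subset\mathbb A^{n+s+1}.$$

This differs from the parameter of the same name in [KPS]. Let $y,t$ be new variables, and set
$$S:=\mathbb Z[y,yx_1,\dots,yx_n]\ \subset\ A:=S[t,tf_1,\dots,tf_s]\ \subset\ R[y,t].$$
The ring $S$ is a polynomial ring in $y_0:=y$ and $y_j:=yx_j$. It contains the forms $F_i:=y^df_i$ of degree $d$.

We grade $A$ by the total degree in $y$ and $t$, so that all its listed generators have degree $1$. Then $A\otimes\mathbb Q$ is the homogeneous coordinate ring of the projective closure of $X$, with $z=t/y$. Therefore
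$$\operatorname{rank}A_m=\delta\,\frac{m^{n+1}}{(n+1)!}+O(m^n).\tag{1.2}$$

**Lemma 1.2.** *We have $d+1\le\delta\le(n+1)\mathcal V$ and $\delta\le1+d+\dots+d^n$. In particular, $\delta\le2d^n$ if $d\ge2$.*

*Proof.–* The variety $X$ projects onto the hypersurface $w=zf_i(x)$, which has degree $\deg f_i+1$. This gives the lower bound.

Let $\Delta$ be the standard simplex and $P$ the polytope defining $\mathcal V$, so that $\Delta\subset P\subset d\Delta$. Let $\mathcal C$ be the convex hull of $\Delta\times\{0\}$ and $P\times\{1\}$. Setting $y=1$ embeds $A_m$ into the space of polynomials supported in $m\mathcal C$. By (1.2),
$$\delta\le(n+1)!\operatorname{vol}\mathcal C=(n+1)!\int_0^1\operatorname{vol}\big((1-\tau)\Delta+\tau P\big)\,d\tau .$$
The integrand is at most $\mathcal V/n!$ and at most $(1-\tau+\tau d)^n/n!$. Integration gives both upper bounds. $\Box$

### 1.3 Integral closure

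An element $b$ lies in the integral closure $\overline{\mathfrak a}$ of an ideal $\mathfrak a$ if it satisfies an equation $b^N+a_1b^{N-1}+\dots+a_N=0$ with $a_j\in\mathfrak a^j$. In that case $\nu(b)\ge\nu(\mathfrak a)$ for every valuation $\nu$ which is nonnegative on the ring.

We use the Briançon–Skoda theorem in the form due to Lipman and Sathaye [LS]; see also [HS, §13.3].

**Theorem 1.3.** *In a regular Noetherian ring of finite dimension $\mu\ge1$, every ideal $\mathfrak a$ satisfies $(\overline{\mathfrak a})^{\mu}\subset\mathfrak a$.*

It applies to $R$ with $\mu=n+1$ and to $S$ with $\mu=n+2$.

## 2. Estimates for Rees valuations

### 2.1 Torsion in a chain of lattices

Hadamard's inequality is a familiar way to bound the torsion of a cokernel (see Gabber's lemma in [Sou]). We need a version for a whole chain, with a bound that does not depend on its length.

**Lemma 2.1.** *Let $\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_{m+1}=0$ be subgroups of $\mathbb Z^M$, each generated by vectors of Euclidean norm at most $B$. Set $N:=\operatorname{rank}\Lambda_0$. Then*
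$$\prod_{j=0}^m\#(\Lambda_j/\Lambda_{j+1})_{\rm tors}\le B^N .$$

*Proof.–* For each $j$, choose among the given generators of $\Lambda_j$ a set $\mathcal B_j$ which maps to a basis of $(\Lambda_j/\Lambda_{j+1})\otimes\mathbb Q$. The union of these sets is a basis of $\Lambda_0\otimes\mathbb Q$. Let $\Lambda'$ be the lattice it spans. The Gram determinant of $\Lambda_0$ is a positive integer, so Hadamard's inequality gives $[\Lambda_0:\Lambda']\le B^N$.

The finite group $\Lambda_0/\Lambda'$ has a filtration with quotients
$$Q_j:=\Lambda_j\big/\big(\Lambda_{j+1}+(\Lambda'\cap\Lambda_j)\big).$$
The group $\Lambda'\cap\Lambda_j$ is spanned by $\mathcal B_j\cup\dots\cup\mathcal B_m$. Its image in $\Lambda_j/\Lambda_{j+1}$ is therefore free on $\mathcal B_j$. Hence the torsion subgroup of $\Lambda_j/\Lambda_{j+1}$ injects into $Q_j$, and the lemma follows. $\Box$

### 2.2 An arithmetic Bézout inequality

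Let $J:=(tf_1,\dots,tf_s)\subset A$. Consider the extended Rees algebra and the associated graded ring
$$\mathcal R:=A[u,\,Ju^{-1}],\qquad G:=\mathcal R/(u)=\bigoplus_{j\ge0}J^j/J^{j+1}.$$
The normalization $\overline{\mathcal R}$ is finite over $\mathcal R$, because $\mathcal R$ is a finitely generated domain over $\mathbb Z$.

The finitely many height one primes of $\overline{\mathcal R}$ containing $u$ define discrete valuations $\nu$ with value group $\mathbb Z$. We call them the *Rees valuations* of the system, and we set $r_\nu:=\nu(u)\ge1$. Each $\nu$ is nonnegative on $A$. Also $\nu(J)\ge r_\nu$, since $J\subset u\mathcal R$. For $b\in A$,
$$\nu(b)\ge r_\nu\ \text{ for all }\nu\quad\Longrightarrow\quad b\in\overline J .\tag{2.1}$$
Indeed, the hypothesis puts $b/u$ in $\overline{\mathcal R}$. In an integral equation of degree $N$ for $b/u$ over $\mathcal R$, the coefficient of $u^{-N}$ is an equation of integral dependence of $b$ on $J$.

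We call $\nu$ *vertical* if $\nu(p)>0$ for some prime number $p$. This prime is unique, and we denote it by $p_\nu$. Otherwise we call $\nu$ *horizontal*.

**Theorem 2.2.** *We have*
$$\sum_{\nu\ \rm horizontal}r_\nu\le\delta,\qquad\sum_{\nu\ \rm vertical}r_\nu\log p_\nu\le(n+2)\,\delta\log H .$$

The first inequality is a variant of the degree bound in [EL]. The second is its arithmetic counterpart.

*Proof.–* We first pass from valuations to lengths. A finitely generated domain over $\mathbb Z$ satisfies the dimension formula: the height of a prime and the dimension of its quotient add up to the dimension of the ring. Here $\dim\mathcal R=\dim\overline{\mathcal R}=n+4$.

It follows that $\dim G/\mathfrak P=n+3$ for each minimal prime $\mathfrak P$ of $G$, and that every Rees valuation lies over such a prime. Let $\ell_{\mathfrak P}$ be the length of $G_{\mathfrak P}$. By [Fu, Example 1.2.3],
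$$\ell_{\mathfrak P}=\sum_{\nu\mid\mathfrak P}r_\nu\,[\kappa(\nu):\kappa(\mathfrak P)]\ \ge\ \sum_{\nu\mid\mathfrak P}r_\nu .\tag{2.2}$$

Give $G$ the grading inherited from $A$:
$$G_m=\bigoplus_{j=0}^m(J^j)_m/(J^{j+1})_m .$$
Since $A$ and $J$ are generated in degree $1$, the ring $G$ is generated over $G_0=\mathbb Z$ by $G_1$. Its minimal primes are graded.

Suppose that $\mathfrak P\cap\mathbb Z=0$. Then $G/\mathfrak P$ has transcendence degree $n+2$ over $\mathbb Q$, so it contains $n+2$ algebraically independent elements of degree $1$. Thus
$$\operatorname{rank}(G/\mathfrak P)_m\ge\binom{m+n+1}{n+1}.$$
In a graded prime filtration of $G$, shifts of $G/\mathfrak P$ occur $\ell_{\mathfrak P}$ times. On the other hand, $\operatorname{rank}G_m=\operatorname{rank}A_m$. Letting $m\to\infty$, we obtain the first inequality from (1.2) and (2.2).

Now suppose that $\mathfrak P$ contains a prime number $p_{\mathfrak P}$. Then $G/\mathfrak P$ has transcendence degree $n+3$ over its prime field, so
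$$\log\#(G/\mathfrak P)_m\ge\binom{m+n+2}{n+2}\log p_{\mathfrak P}.$$
Let $T\subset G$ be the graded ideal of $\mathbb Z$-torsion elements. As $p_{\mathfrak P}$ is nilpotent in $G_{\mathfrak P}$, we have $T_{\mathfrak P}=G_{\mathfrak P}$. A graded prime filtration of $T$ therefore gives
$$\log\#T_m\ \ge\ \frac{m^{n+2}}{(n+2)!}\sum_{\mathfrak P\cap\mathbb Z\ne0}\ell_{\mathfrak P}\log p_{\mathfrak P}\ -\ O(m^{n+1}).\tag{2.3}$$

To bound $T_m$ from above, identify polynomials in $R[y,t]$ with their vectors of coefficients. Each group $(J^j)_m$ is generated by products of $m$ of the listed generators of $A$. These products have length at most $H^m$. Lemma 2.1, applied to $\Lambda_j:=(J^j)_m$, gives
$$\log\#T_m\le m\log H\cdot\operatorname{rank}A_m=\delta\log H\,\frac{m^{n+2}}{(n+1)!}+O(m^{n+1}).$$
Comparing with (2.3) and using (2.2), we obtain the second inequality. $\Box$

### 2.3 Estimates for exponents and degrees

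Set
$$L:=\lfloor(n+2)\,\delta\log_2H\rfloor,\qquad a_0:=\prod_{\nu\ \rm vertical}p_\nu^{\,r_\nu}.$$
By Theorem 2.2, we have $r_\nu\le L$ for all $\nu$, and $\log a_0\le(n+2)\delta\log H$.

**Proposition 2.3.** *Let $g\in R$ be a nonzero polynomial of degree $e$. Assume one of the following.*

1. *$g\in\overline I$, and $k:=L$.*
2. *$g$ is a product of $L$ elements of $\sqrt I$, and $k:=L$.*
3. *$g$ is $a_0$ times a product of $\delta$ elements of $R$ which vanish at all complex zeros of $I$, and $k:=\delta$.*

*Then $g\in\overline I$. Moreover, $g^{n+2}=p_1f_1+\dots+p_sf_s$ for some $p_i\in R$ with*
$$\deg p_i\le(n+2)(k+e+d)-d .$$

*Proof.–* Set $b:=y^{k+e}t\,g\in A$. We claim that $\nu(b)\ge r_\nu$ for every Rees valuation $\nu$. We have
$$\nu(b)=k\,\nu(y)+\nu(t)+\nu(y^eg),$$
and the three terms are nonnegative.

In case 3, the element $b$ is divisible by $a_0$ in $A$, which settles the vertical valuations. In all remaining situations $r_\nu\le k$, so the claim holds when $\nu(y)>0$.

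Assume then that $\nu(y)=0$. The valuation $\nu$ is nonnegative on $R$, and
$$r_\nu\le\nu(J)=\nu(t)+\nu(I).$$
This proves the claim when $\nu(I)=0$. It also proves it in case 1, where $\nu(g)\ge\nu(I)$.

There remain cases 2 and 3 with $\nu(I)>0$. The center of $\nu$ in $R$ is then a prime containing $I$. In case 3 it meets $\mathbb Z$ in $0$, so it contains every polynomial which vanishes at the complex zeros of $I$. In both cases the $k$ given factors of $g$ lie in this prime. Hence $\nu(g)\ge k\ge r_\nu$, and the claim is proved.

By (2.1), there is an equation $b^N+\sum_ja_jb^{N-j}=0$ with $a_j\in J^j$. Both $A$ and $J$ are also graded by the degree in $t$, and the part of $A$ of degree $0$ in $t$ is $S$. We may therefore assume that $a_j$ is homogeneous of degree $j$ in $t$, which means that
$$a_j\in t^j\sum_{|\beta|=j}S\,f^\beta .$$
Multiplying the equation by $(y^d/t)^N$ shows that $y^{k+e+d}g$ is integral over the ideal $(F_1,\dots,F_s)$ of $S$.

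Setting $y=1$, we get $g\in\overline I$. By Theorem 1.3, the form $(y^{k+e+d}g)^{n+2}$ is a combination of the $F_i$, and the cofactors can be taken homogeneous of degree $(n+2)(k+e+d)-d$. Setting $y=1$ again gives the $p_i$. $\Box$

**Corollary 2.4.** *Let $\mathfrak r\subset R$ be the ideal of polynomials vanishing at the complex zeros of $I$. Then*
$$(\sqrt I\,)^{(n+1)L}\subset I,\qquad a_0^{\,n+1}\,\mathfrak r^{(n+1)\delta}\subset I .$$

*Proof.–* Cases 2 and 3 give $(\sqrt I\,)^L\subset\overline I$ and $a_0\mathfrak r^\delta\subset\overline I$. Apply Theorem 1.3 in $R$. $\Box$

The second inclusion is a strong Nullstellensatz over $\mathbb Q$ in which a single denominator serves for all polynomials of $\mathfrak r$.

## 3. An effective Nullstellensatz over $\mathbb Z$

### 3.1 An archimedean Łojasiewicz inequality

The finite map used below is Jelonek's [Je]. The height of its implicit equation was estimated in [DKS] by arithmetic intersection theory. For a bound in terms of $\delta$, Siegel's lemma is enough.

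**Proposition 3.1.** *Let $g\in R$ be a nonzero polynomial of degree $e$ and length at most $H$ which is integral over the ideal $I\,\mathbb Q[x]$. Set*
$$\delta_1:=(e+1)\delta,\qquad B:=(n+s)\,\delta H,\qquad C:=(12B)^{(2n+5)\delta_1}.$$
*Then $|g(x)|\le C\,\langle x\rangle^{\delta_1}|f(x)|$ for all $x\in\mathbb C^n$.*

*Proof.–* Let $X_0\subset\mathbb A^{n+s}$ be the variety with coordinate ring $\mathbb Q[x,zf_1,\dots,zf_s]$. It has dimension $n+1$. It is the closure of a linear image of $X$, so its degree is at most $\delta$.

Evaluate the Chow form of its projective closure at the hyperplane at infinity and at $n+1$ generic linear forms without constant term. The result is a nonzero polynomial of degree at most $\delta$ in each coefficient. Hence it does not vanish for some choice of coefficients in $\{0,\dots,\delta\}$. We obtain polynomials
$$\Psi_i=\sum_{j=1}^nu_{ij}x_j+\sum_{j=1}^sv_{ij}\,zf_j\qquad(0\le i\le n)$$
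of length at most $B$ which define a finite map $X_0\to\mathbb A^{n+1}$.

By hypothesis, $zg$ is integral over $\mathbb Q[X_0]$, hence over the polynomial ring $\mathbb Q[\Psi_0,\dots,\Psi_n]$. Let $E\in\mathbb Z[Y_0,\dots,Y_n,Z]$ be a primitive multiple of its minimal polynomial. The leading coefficient of $E$ in $Z$ is a nonzero integer, and $E$ generates the ideal of relations between $\Psi_0,\dots,\Psi_n,zg$.

The hypersurface $E=0$ is the closure of a linear image of
$$(X\times\mathbb A^1)\cap\{w=zg(x)\}.$$
The Bézout inequality therefore gives $\deg E\le\delta_1$.

Next we bound the length of $E$. Set $k:=2(n+2)\delta_1$. The space of polynomials $Q(Y,Z)$ of degree at most $k$ has dimension
$$M:=\binom{k+n+2}{n+2}\le2^{3k/2}.$$
The multiples of $E$ form a subspace of dimension at least
$$\binom{k-\delta_1+n+2}{n+2}\ge M\Big(1-\frac{(n+2)\delta_1}k\Big)=\frac M2 .$$
Thus the condition $Q(\Psi,zg)=0$ reduces to at most $M/2$ linear equations, with integer coefficients bounded by $B^k$. Siegel's lemma [BG, Lemma 2.9.1] gives a nonzero integer solution $Q$ with coefficients bounded by $MB^k$.

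The polynomial $E$ divides $Q$ in $\mathbb Z[Y,Z]$. By (1.1),
$$\|E\|_1\le(n+3)^{\delta_1}\,\mathrm M(Q)\le2^{k/2}M^2B^k\le(12B)^k .$$

Finally, let $x\in\mathbb C^n$ with $f(x)\ne0$, and take $z:=\langle x\rangle/|f(x)|$. Then $|\Psi_i(x,z)|\le B\langle x\rangle$. The number $zg(x)$ is a root of $E(\Psi(x,z),Z)$, whose leading coefficient has absolute value at least $1$. Hence
$$|z\,g(x)|\le\|E\|_1\,(B\langle x\rangle)^{\delta_1}.$$
This proves the inequality where $f(x)\ne0$. It extends to $\mathbb C^n$ by continuity. $\Box$

### 3.2 A division lemma

Write $|f|_2^2:=\sum_i|f_i|^2$. We use the following case of Skoda's theorem [Sk, Théorème 1]. It is obtained by adding zero functions to the system until $s>n$ and taking his parameter $\alpha$ equal to $(n+1)/n$.

**Theorem 3.2.** *Let $\psi$ be plurisubharmonic on $\mathbb C^n$, and let $w$ be an entire function such that*
$$\mathcal I:=\int_{\mathbb C^n}|w|^2\,|f|_2^{-2(n+2)}e^{-\psi}<\infty .$$
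*Then $w=\sum_iq_if_i$ for entire functions $q_i$ which satisfy*
$$\int_{\mathbb C^n}\sum_i|q_i|^2\,|f|_2^{-2(n+1)}e^{-\psi}\le(n+1)\,\mathcal I .$$

**Main Lemma 3.3.** *Let $U=p_1f_1+\dots+p_sf_s\ne0$, with $p_i\in R$ and $\deg p_i\le D-d$. Let $g\in R$ satisfy*
$$|g(x)|\le C\,\langle x\rangle^k\,|f(x)|\qquad(x\in\mathbb C^n)$$
*for some $C\ge1$ and some integer $k\ge0$. Set $D':=(n+2)(k+d)$. Then there are $g_1,\dots,g_s\in R$ such that*

- $Ug^{n+2}=g_1f_1+\dots+g_sf_s$,
- $\deg g_if_i\le D+D'$,
- $h(g_i)\le\log\|U\|_1+(n+2)\log(2CD'sH)$.

*Proof.–* We first divide $w:=g^{n+2}$ over $\mathbb R$. Apply Theorem 3.2 with
$$\psi:=2N\log\langle x\rangle,\qquad N:=(n+2)k+n+1 .$$
Since $\int\langle x\rangle^{-2n-2}=(n+1)\pi^n$, we have $\mathcal I\le(n+1)\pi^nC^{2(n+2)}$. Also $|f|_2\le\sqrt s\,H\langle x\rangle^d$. Therefore
$$\int_{\mathbb C^n}|q_i|^2\,\langle x\rangle^{-2N-2(n+1)d}\le(n+1)^2\pi^n\,C^{2(n+2)}(sH^2)^{n+1}.\tag{3.1}$$

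The weight in (3.1) is invariant under rotation of each coordinate. The integral is thus the sum of the contributions of the Taylor monomials of $q_i$. A monomial $x^\alpha$ has a finite integral only if $|\alpha|+n<N+(n+1)d$, that is, only if $|\alpha|\le D'-d$. So the $q_i$ are polynomials of degree at most $D'-d$.

For such $\alpha$, the integral of $|x^\alpha|^2$ over the unit polydisc is $\pi^n/\prod_j(\alpha_j+1)\ge\pi^n/D'^{\,n}$. By (3.1), the coefficients of the $q_i$ are bounded by
$$K:=C^{n+2}(2D'sH)^{n+1}.$$
Taking real parts of the coefficients, we may assume that $q_i\in\mathbb R[x]$.

We now round. Set $c_{ij}:=q_ip_j-q_jp_i$. This matrix is skew-symmetric, and
$$\sum_jc_{ij}f_j=Uq_i-wp_i .$$
For $i<j$, let $\tilde c_{ij}\in R$ be obtained by rounding each coefficient of $c_{ij}$ to a nearest integer. Complete these entries to a skew-symmetric matrix, and set
$$g_i:=wp_i+\sum_j\tilde c_{ij}f_j\ \in R .$$
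Skew-symmetry gives $\sum_ig_if_i=Uw$, and we have $\deg g_i\le D+D'-d$. Moreover,
$$g_i=Uq_i+\sum_j(\tilde c_{ij}-c_{ij})f_j .$$
The coefficients of $g_i$ are therefore bounded by
$$\|U\|_1K+sH/2\ \le\ \|U\|_1\,(2CD'sH)^{n+2}.\qquad\Box$$

### 3.3 Proof of Theorems 1 and 2

**Theorem 3.4.** *Let $g\in\overline I$ be a nonzero polynomial of degree $e$ and length at most $H$. Then there are $g_1,\dots,g_s\in R$ such that*

- $g^{2n+4}=g_1f_1+\dots+g_sf_s$,
- $\deg g_if_i\le(n+2)^2\,\delta\,(\log_2H+e+1)$,
- $h(g_i)\le2(n+3)^2(e+1)\,\delta\log\big(12(n+s)\delta H\big)$.

*Proof.–* Keep the notation of Proposition 3.1. We apply Main Lemma 3.3 with $U:=g^{n+2}$. Case 1 of Proposition 2.3 allows us to take $D:=(n+2)(L+e+d)$. Proposition 3.1 allows us to take $k:=\delta_1$ and the constant $C$ defined there.

By Lemma 1.2, $\delta_1\ge(e+1)(d+1)$. Hence $\delta_1\ge2$, $e+d\le\delta_1$ and $D'\le2(n+2)\delta_1$. As $n+2\ge3$, we get
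$$D+D'\le(n+2)(L+3\delta_1)\le(n+2)^2\,\delta\,(\log_2H+e+1).$$

For the height, note that $(n+2)s\le(n+s)^2$. Therefore
$$2D'sH^2\le4\delta_1(n+s)^2H^2\le(12B)^{\delta_1}.\tag{3.2}$$
Since $\|U\|_1\le H^{n+2}$, we conclude that
$$h(g_i)\le(n+2)\log(2CD'sH^2)\le(n+2)(2n+6)\,\delta_1\log(12B).\qquad\Box$$

For $d\ge2$ we have $\delta\le2d^n$. Theorem 2 then follows from Corollary 2.4 and Theorem 3.4. Theorem 1 is the case $g=1$, because $\log_2H+1\le2\log_2H$. The sparse versions follow in the same way from $\delta\le(n+1)\mathcal V$.

## 4. Intrinsic and sparse estimates

### 4.1 Proof of Theorem 3

We first turn a $p$-adic inequality into an ideal membership. The ratio $\lambda_p(k)/\log p$ need not be an integer, and rounding it up could cost too much. A ramified extension lets us round down instead.

**Lemma 4.1.** *Suppose that $\lambda_p(k)<\infty$. Set*
$$D:=(n+2)(k+d),\qquad m_p:=\big\lfloor(n+2)\lambda_p(k)/\log p\big\rfloor .$$
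*Then $p^{m_p}y_0^D$ lies in the ideal $(F_1,\dots,F_s)$ of $\mathbb Z_p[y_0,\dots,y_n]$.*

*Proof.–* Choose integers $c\ge0$ and $N\ge1$ such that
$$c/N\ge\lambda_p(k)/\log p,\qquad\lfloor(n+2)c/N\rfloor=m_p .$$
Let $\varpi^N=p$, and let $O:=\mathbb Z_p[\varpi]$, a discrete valuation ring. The ring $S':=O[y_0,\dots,y_n]$ is regular of dimension $n+2$. We claim that $W:=\varpi^cy_0^{k+d}$ is integral over $(F_1,\dots,F_s)S'$.

Suppose that it is not. Then the elements $F_i/W$ generate a proper ideal $\mathfrak b$ of $S'':=S'[F_1/W,\dots,F_s/W]$, since a relation $1\in\mathfrak b$ would give an equation of integral dependence. The ring $S''/\mathfrak b$ is the quotient of $S'$ by a proper homogeneous ideal. Hence $\mathfrak b+(\varpi)$ is still a proper ideal of $S''$.

Take a valuation ring of the fraction field which contains $S''$ and whose maximal ideal contains $\mathfrak b+(\varpi)$. It shows that the system
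$$|y_j|\le1\quad(0\le j\le n),\qquad|F_i(y)|<|W(y)|\quad(1\le i\le s)$$
has a solution in a valued field extension of the fraction field of $O$. The theory of algebraically closed nontrivially valued fields is model complete [Ro]. So the system also has a solution $\xi$ over $\overline{\mathbb Q}_p$.

We have $\xi_0\ne0$. The point $x:=(\xi_1/\xi_0,\dots,\xi_n/\xi_0)$ satisfies $\langle x\rangle_p\le|\xi_0|_p^{-1}$, and so
$$\langle x\rangle_p^k\,|f(x)|_p<p^{-c/N}\le\exp(-\lambda_p(k)).$$
This contradicts the definition of $\lambda_p(k)$ and proves the claim.

By Theorem 1.3, $\varpi^{(n+2)c}y_0^D\in(F_1,\dots,F_s)S'$. Write $(n+2)c=m_pN+j$ with $0\le j<N$. The ring $S'$ is free over $\mathbb Z_p[y_0,\dots,y_n]$ with basis $1,\varpi,\dots,\varpi^{N-1}$. Taking the component along $\varpi^j$ proves the lemma. $\Box$

*Proof of Theorem 3.–* Consider an identity (2) with $\deg g_i\le k$, and set $\eta:=\max_i\{h(a),h(g_i)\}$. Evaluating it at points over $\overline{\mathbb Q}_p$ and over $\mathbb C$, we find
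$$\lambda_p(k)\le-\log|a|_p,\qquad\lambda_\infty(k)\le\eta+\log s+n\log(k+1)-\log|a| .$$
The product formula gives the first assertion.

Conversely, assume that $\lambda(k)<\infty$. Then $a:=\prod_pp^{m_p}$ is a well-defined positive integer, and
$$\log a\le(n+2)\sum_p\lambda_p(k).$$
Consider the class of $ay_0^D$ in the finitely generated abelian group $\big(S/(F_1,\dots,F_s)\big)_D$. By Lemma 4.1, it vanishes after tensoring with $\mathbb Z_p$ for every $p$. Hence it is zero, and $a=\sum_ip_if_i$ with $p_i\in R$ and $\deg p_i\le D-d$.

Now apply Main Lemma 3.3 with $U:=a$, $g:=1$ and $C:=\exp\lambda_\infty(k)$. Here $D'=D$, and the second assertion follows. $\Box$

**Example 4.2.** Let $d\ge2$, let $M>nd$ be a prime number, and take
$$f_i:=x_i^d\quad(1\le i\le n),\qquad f_{n+1}:=M-x_1-\dots-x_n .$$
We have $|f(x)|_M\ge M^{-d}$ at the place $M$, and $|f(x)|_v\ge1$ at all other places. Thus $\lambda(0)\le d\log M$.

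In any identity (2), reduction modulo $x_1^d,\dots,x_n^d$ shows that the coefficient of $(x_1\cdots x_n)^{d-1}$ in $g_{n+1}$ equals
$$\frac{a\,(n(d-1))!}{((d-1)!)^n\,M^{n(d-1)+1}} .$$
This number must be an integer. Hence $\deg g_{n+1}\ge n(d-1)$ and $h(a)\ge n(d-1)\log M$. For large $d$ and $M$, both upper bounds in Theorem 3 are therefore attained up to an absolute constant.

### 4.2 Estimates for the sparse case

**Theorem 4.3.** *Assume that $f_1,\dots,f_s$ have no common zero in $\mathbb C^n$. Then there is an identity (2) with*

- $\deg g_if_i\le4(n+2)\,\delta$,
- $h(a)\le(n+2)^2\,\delta\log H$,
- $h(g_i)\le3(n+3)^2\,\delta\log\big(12(n+s)\delta H\big)$.

*Proof.–* There are no complex zeros, so case 3 of Proposition 2.3 applies to the constant $a_0$. It expresses $a:=a_0^{n+2}$ as $\sum_ip_if_i$ with $\deg p_i\le D-d$, where $D:=(n+2)(\delta+d)\le2(n+2)\delta$. The bound for $h(a)$ follows from Theorem 2.2.

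The ideal $I\,\mathbb Q[x]$ contains $1$, so Proposition 3.1 applies to $g=1$, with $\delta_1=\delta$. Use Main Lemma 3.3 with $U:=a$, $g:=1$ and $k:=\delta$. Then $D'=D$, which gives the degree bound. By (3.2),
$$h(g_i)\le h(a)+(n+2)(2n+6)\,\delta\log(12B),$$
and the height bound follows. $\Box$

Corollary 4 follows from this theorem and the inequality $\delta\le(n+1)\mathcal V$ of Lemma 1.2.
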